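\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,textwidth=5.6in,textheight=8.3in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\norm}[1]{\|#1\|}
\numberwithin{equation}{section}
\title{A Kadison--Singer theorem for subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove Weaver's form of the Kadison--Singer theorem in $\ell_p$ for every $1\le p\le2$. If the $\ell_p$ Lewis weights of a matrix $A$ are at most $\tau$, its rows can be split into two sets, each carrying a fraction $\frac12\pm C\sqrt\tau\log^{5/2}(\mathrm e/\tau)$ of $\norm{Ax}_p^p$ for every $x$. The constant is absolute, the power of $\tau$ is optimal, and the statement fails for $p>2$.
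\end{abstract}
\maketitle

\section{Introduction}
In 1959, Kadison and Singer \cite{KS} asked whether the pure states of the diagonal algebra extend uniquely to $B(\ell_2)$. Weaver \cite{Weaver} reformulated the question as a splitting problem: if no row of a matrix $A$ is individually important, can the rows be divided into two sets, each responsible for a definite part of $\norm{Ax}_2^2$ for every $x$? Marcus, Spielman and Srivastava \cite{MSS} proved that they can. Further proofs appeared in 2026; see, for instance, \cite{AkS,EJ}. All of them concern quadratic forms.

For $p\ne2$, splitting the rows in half is the inductive step in an older problem, that of embedding an $n$-dimensional subspace of $L_p$ almost isometrically into $\ell_p^N$ with $N$ small. After the work of Schechtman \cite{Sch} and of Bourgain, Lindenstrauss and Milman \cite{BLM}, Talagrand \cite{T1,T2} obtained $N=O(n\log n)$ for $p=1$ and $N=O_p(n\log n(\log\log n)^2)$ for $1<p<2$; see the survey \cite{JS}. Cohen and Peng \cite{CP} recast these results in terms of Lewis weights. In all these papers the rows are chosen at random, and a logarithmic loss is then unavoidable.

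Recently, Reis and Rothvoss \cite{RR} removed the logarithm from the embedding problem for $p=1$, and the preprint \cite{EW} applies the Lov\'asz local lemma to sampling discretization for $p>2$. These results produce one good sample of rows, as the theorem of Batson, Spielman and Srivastava \cite{BSS} does for $p=2$. Weaver's problem asks for more: every row must be assigned to a part, no row may be reweighted, and both parts must be good. To our knowledge, no dimension-free theorem of this kind was known for any $p\in[1,2)$.

We write $[N]=\{1,\ldots,N\}$, and $z_I$ is the restriction of $z\in\R^N$ to $I\subseteq[N]$. The letters $C,c$ denote positive absolute constants, which may change from line to line. Let $E\subseteq\R^N$ be a subspace with orthogonal projection $P$. Its \emph{leverage scores} are the numbers $P_{ii}=\norm{Pe_i}_2^2$. They are all at most $\tau$ precisely when
\begin{equation}\label{lev}
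 \norm z_\infty^2\le\tau\norm z_2^2\qquad(z\in E).
\end{equation}
Let $A\in\R^{N\times n}$ have rank $n$ and nonzero rows $a_1,\ldots,a_N$. For $1\le p\le2$, the theorem of Lewis \cite{Lewis} (see \cite{CP} for this form) gives unique positive numbers $w_i$ such that
\begin{equation}\label{lewis}
 w_i^{2/p}=\Big\langle a_i,\Big(\sum_jw_j^{1-2/p}a_ja_j^t\Big)^{-1}a_i\Big\rangle,\qquad\sum_iw_i=n.
\end{equation}
These are the \emph{$\ell_p$ Lewis weights} of $A$. They coincide with the leverage scores of the range of $A$ if $p=2$, and also if those scores are all equal. The problem is the following.

\medskip
\noindent\textit{Weaver's problem in $\ell_p$.} Given $\eta>0$, is there $\tau>0$, independent of $N$ and $n$, such that every $A$ with $\ell_p$ Lewis weights at most $\tau$ admits signs $\varepsilon_i=\pm1$ with
\begin{equation}\label{problem}
 \Big|\sum_i\varepsilon_i|(Ax)_i|^p\Big|\le\eta\norm{Ax}_p^p\qquad(x\in\R^n)\,?
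\end{equation}

Three examples show what can be expected. In each of them all the leverage scores equal $\tau$.

First, random signs do not work. Let $E$ consist of the vectors that are constant on each of $n$ disjoint blocks of length $1/\tau$. For large $n$, with high probability some block receives only plus signs.

Second, $\eta$ cannot be of smaller order than $\sqrt\tau$. Let $t$ be even and $E=\{(x_u-x_v)_{u<v}:x\in\R^t\}$, so that $\tau=2/t$. Fix any signs on the edges of the complete graph, and divide the vertices into two halves, as in \cite{ES}. Khintchine's inequality gives sets $S,T$ in opposite halves such that the signs on $S\times T$ sum to at least $t^{3/2}/16$ in modulus. One of the cuts defined by $S$, $T$ and $S\cup T$ then has signed size at least $t^{3/2}/24$ in modulus, and it has at most $t^2/4$ edges. Testing on the indicator of that set gives $\eta\ge\sqrt\tau/9$ for every $p$.

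Third, the answer is negative for $p>2$. Let the rows of $A$ be $1/\tau$ independent random orthonormal bases of $\R^n$, and let $x=a_1$. Then $(Ax)_1=1$, while $\sum_{i>1}|(Ax)_i|^p\le\tau^{-1}\max_{i>1}|\langle a_i,a_1\rangle|^{p-2}$ tends to zero in probability as $n\to\infty$.

We solve the problem for all $1\le p\le2$. Put
\[
 \delta(\tau)=\sqrt\tau\,\log^{5/2}(\mathrm e/\tau)\qquad(0<\tau\le1).
\]
Under the hypothesis \eqref{lev}, one choice of signs serves all the exponents.

\begin{theorem}\label{main}
Let $0<\tau\le1$, let $E\subseteq\R^N$ satisfy \eqref{lev}, and let $c_1,\ldots,c_N\in[0,1]$. There are signs $\varepsilon_i=\pm1$ such that
\begin{equation}\label{mainest}
 \Big|\sum_i\varepsilon_ic_i|z_i|^p\Big|\le C\delta(\tau)\norm z_p^p\qquad(z\in E,\ 1\le p\le2).
\end{equation}
\end{theorem}

\begin{theorem}\label{mainlewis}
Let $1\le p\le2$, and suppose that the $\ell_p$ Lewis weights of $A$ are at most $\tau$. If $r$ is a power of two with $r\tau\le c$, there is a partition $[N]=I_1\cup\cdots\cup I_r$ such that
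\[
 \Big|\,r\norm{(Ax)_{I_s}}_p^p-\norm{Ax}_p^p\,\Big|\le C\delta(r\tau)\norm{Ax}_p^p\qquad(x\in\R^n,\ 1\le s\le r).
\]
In particular, \eqref{problem} holds with $\eta=C\delta(\tau)$.
\end{theorem}

By the second example, these estimates are optimal apart from the power of $\log(\mathrm e/\tau)$. For $p=2$ that factor is absent in \cite{MSS}; we do not know whether it can be removed for $p<2$. Our proof does not use \cite{MSS}.

The proof has two points of contact with the work of Pellegrino and Teixeira on $\ell_p\to\ell_q$ norms of Gaussian matrices \cite[Section 3]{PT}. They keep one truncation level for all the successive approximations of a vector, so that every increment lives on a controlled number of active coordinates. They also split the entries by size, treating the small ones by a union bound and the large ones on connected supports, as in \cite{Latala,LS}. An analogue of the first device appears in Subsection~\ref{sec:level}, and we adapt the second in Subsections~\ref{sec:codes} and~\ref{sec:approx}.

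There are two differences. Since random signs fail, the union bound is replaced by the local lemma, which Bilu and Linial \cite{BL} applied to connected sets in a similar way. More seriously, the rows of a projection are merely square summable, so its small entries give no gain. We therefore split the entries at every scale, and use a sparse sample to record where the support of a vector is dense. This sample plays the part of a fingerprint in the container method \cite{KW}. The resulting Lemmas~\ref{kraft} and~\ref{approx} are the main new ingredients.

Repeated halving gives embeddings of linear dimension.

\begin{corollary}\label{embed}
Let $1\le p\le2$ and $0<\eta<1$. Every $n$-dimensional subspace of real $L_p$ is $(1+\eta)$-isomorphic to a subspace of $\ell_p^{N'}$ with $N'\le Cn\eta^{-2}\log^5(\mathrm e/\eta)$.
\end{corollary}

This removes the logarithms of $n$ from the bounds of \cite{BLM,T1,T2}. For $p=1$ that was already achieved in \cite{RR}, and our claim of novelty concerns Theorems~\ref{main} and~\ref{mainlewis}.

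\section{Proof of Theorem \ref{main}}
The left side of \eqref{mainest} never exceeds $\norm z_p^p$. After increasing $\tau$ by a factor of at most four, we may therefore assume that $\tau=4^{-m}$, where the integer $m$ exceeds a large absolute constant. Throughout this section,
\[
 L=\tau^{-2},\qquad D=L^{41}.
\]

\subsection{Probabilistic notation and estimates}
For independent uniform signs, Hoeffding's inequality reads
\begin{equation}\label{hoeff}
 \prob\big(|\langle\varepsilon,v\rangle|>t\norm v_2\big)\le2\mathrm e^{-t^2/2}.
\end{equation}
We write $|\cdot|$ for the Euclidean norm of $\R^2$ or $\R^3$. If $\xi_j$ are independent centered random vectors in $\R^2$ with $|\xi_j|\le t_j$, expansion of the fourth power gives
\begin{equation}\label{fourth}
 \E\Big|\sum_j\xi_j\Big|^4\le3\Big(\sum_jt_j^2\Big)^2.
\end{equation}
By Markov's inequality, two nonnegative random variables are, with positive probability, both at most three times their means.

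We use the local lemma in the following form \cite[Chapter 5]{AS}. Consider finitely many events $\mathcal B_\omega$, where $\mathcal B_\omega$ is determined by the signs in a set $J_\omega\subseteq[N]$. If there are numbers $\pi_\omega\in[0,\frac12]$ with
\begin{equation}\label{lll}
 \prob(\mathcal B_\omega)\le\pi_\omega\exp\Big(-2\sum_{\omega':J_{\omega'}\cap J_\omega\ne\varnothing}\pi_{\omega'}\Big)
\end{equation}
for every $\omega$, then some choice of signs avoids all the events. This follows from the usual statement because $1-t\ge\mathrm e^{-2t}$ on $[0,\frac12]$.

Matrices act on $(\R^2)^N$ in the obvious way. For $v$ in $\R^N$ or $(\R^2)^N$, put
\[
 \Phi(v)=\sum_i\min\{|v_i|,1\}^4.
\]
Then $\Phi(u+v)\le8\Phi(u)+8\Phi(v)$ and $\Phi(v)\le\norm v_2^2$. For $0<t\le1$, we have $\Phi(v/t)\le t^{-4}\Phi(v)$, and at most $t^{-4}\Phi(v)$ coordinates of $v$ exceed $t$ in modulus.

\subsection{Codes and connected supports}\label{sec:codes}
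Write $P=\sum_{k=1}^KP_k$, where $P_k$ retains the entries with $L^{-20k}<|P_{ij}|\le L^{-20(k-1)}$. For $k\ge1$, let $d_k$ be the distance in the graph on $[N]$ that joins $i$ and $j$ when $|P_{ij}|>L^{-20k}$. Then $d_{k+1}\le d_k$. This graph has degrees at most $L^{40k}$, so a $d_k$-ball of integer radius $R$ has at most $D^{kR}$ points.

The overlap of two columns at scale $k$ is measured by
\[
 Q_k(j,j')=\sum_i\frac{P_k(i,j)^2P_k(i,j')^2}{\kappa_k(i)},\qquad\kappa_k(i)=2^{-k}+\sum_jP_k(i,j)^2.
\]
The matrix $Q_k$ is symmetric and nonnegative, and $Q_k(j,j')=0$ unless $d_k(j,j')\le2$. Since the rows and columns of $P$ have Euclidean norm at most one,
\begin{equation}\label{Q}
 \sum_k\kappa_k(i)\le2,\qquad\sum_k\sum_{j'}Q_k(j,j')\le1,\qquad Q_k(j,j')\le2^kL^{-40(k-1)}.
\end{equation}

A \emph{node} is a pair $(k,j)\in[K]\times[N]$. A \emph{code} $\omega$ assigns to each node a \emph{mark}
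\[
 \omega_k(j)=(\alpha_k(j),\beta_k(j))\in\Z_{\ge0}\times\Z^2.
\]
Let $[v]_t$ be the vector obtained from $v$ by erasing the coordinates of modulus at most $t$. A code determines vectors $s_k\in[0,\infty)^N$ and $x_k,y_k\in(\R^2)^N$ by the following three recursions, performed in this order:
\begin{align}
 s_k&=[s_{k+1}+Q_k\alpha_k]_{L^{-20(k-1)}}\quad(k=K,\ldots,2),\qquad s_{K+1}=s_1=0,\label{rs}\\
 x_k(j)&=\begin{cases}\beta_k(j),&s_k(j)=0,\\x_{k-1}(j),&s_k(j)\ne0\end{cases}\qquad(k=1,\ldots,K),\label{rx}\\
 y_k&=[y_{k+1}+P_kx_k]_{4^{-k}}\quad(k=K,\ldots,1),\qquad y_{K+1}=0.\label{ry}
\end{align}
The \emph{output} of the code is $y^\omega=y_1$. Informally, $s_k(j)\ne0$ signals that column $j$ overlaps many of the columns in use. In that case the coefficient of $j$ is inherited from the preceding scale and need not be specified again.

A node $(k,j)$ is \emph{active} if at least one of $\omega_k(j),s_k(j),y_k(j)$ is nonzero. At an inactive node $x_k(j)$ vanishes too. Let $Z_k$ be the set of $j$ for which $(k,j)$ is active. The \emph{cost} of the code is
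\begin{equation}\label{cost}
 W(\omega)=\sum_{(k,j):\,\omega_k(j)\ne0}\Big(30k\log D+4\log(1+|\omega_k(j)|)\Big)+\sum_kD^{-4k}|Z_k|.
\end{equation}
Two nodes $(k,i)$ and $(l,j)$ are \emph{close} if $|k-l|\le1$ and $d_{\max\{k,l\}}(i,j)\le4$. This relation divides the active nodes into connected components. The code is \emph{connected} if there is exactly one component. For a component $\Gamma$, let $\omega^\Gamma$ be obtained from $\omega$ by erasing the marks outside $\Gamma$.

\begin{lemma}\label{components}
The codes $\omega^\Gamma$ are connected, their outputs have disjoint supports, and
\[
 y^\omega=\sum_\Gamma y^{\omega^\Gamma},\qquad W(\omega)=\sum_\Gamma W(\omega^\Gamma).
\]
\end{lemma}
\begin{proof}
We claim that each of the variables $s_k(j),x_k(j),y_k(j)$ computed from $\omega^\Gamma$ equals the one computed from $\omega$ if $(k,j)\in\Gamma$, and is zero otherwise. The marks have this property by definition. We argue by induction in the order of computation.

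In \eqref{rs}--\eqref{ry}, a variable is a function of earlier variables and marks, and it is zero when these inputs are zero. The nodes of the inputs and the node of the variable are pairwise close. Hence those among them which are active for $\omega$ lie in one component. If that component is $\Gamma$, the inputs are the same for both codes, and so is the value; a nonzero value forces the node to belong to $\Gamma$. In every other case the inputs for $\omega^\Gamma$ vanish and the node lies outside $\Gamma$. This proves the claim.

Thus the active set of $\omega^\Gamma$ is exactly $\Gamma$, and all the assertions follow.
\end{proof}

The next estimate replaces the usual count of connected sets containing a given vertex.

\begin{lemma}\label{kraft}
For every $i_0\in[N]$,
\[
 \sum_{\omega\ \mathrm{connected},\ y^\omega(i_0)\ne0}\mathrm e^{-W(\omega)}\le1.
\]
\end{lemma}
\begin{proof}
Let $U$ be a random code with independent marks, in which each nonzero value $\xi$ of the mark at $(k,j)$ has probability $D^{-30k}(1+|\xi|)^{-4}$. Since $\sum_{\xi\in\Z^3}(1+|\xi|)^{-4}<\infty$ and $D$ is large, this is well defined, and the mark is zero with probability at least $\exp(-CD^{-30k})$.

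Let $\omega$ be connected, with active set $\Gamma$. Let $\Sigma$ be the set of nodes $(l,j)$ for which some $(k,i)\in\Gamma$ satisfies
\[
 l\ge k-1,\qquad d_{\max\{k+1,l\}}(i,j)\le7.
\]
Then $\Gamma\subseteq\Sigma$. For given $(k,i)$ and $l$ there are at most $D^{7(l+2)}\le D^{21l}$ such indices $j$. Moreover,
\[
 C\sum_{l\ge\max\{1,k-1\}}D^{21l}D^{-30l}\le2CD^{-9k/2}\le D^{-4k}.
\]
By \eqref{cost}, the event $\mathcal E_\omega=\{U=\omega\text{ on }\Sigma\}$ therefore has probability at least $\mathrm e^{-W(\omega)}$.

Suppose that $\mathcal E_\omega$ occurs, and say that a variable \emph{agrees} if it has the same value for $U$ and $\omega$. Let $(k,i)\in\Gamma$ and $l\ge k-1$, and write $d=d_{\max\{k+1,l\}}$. The variable $s_l(j)$ depends only on marks at nodes $(l',j')$ with $l'\ge l$ and $d_{l'}(j,j')\le2$. Hence
\begin{equation}\label{agree}
 s_l(j)\text{ and }\omega_l(j)\text{ agree whenever }d(i,j)\le5.
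\end{equation}

Next, $x_k(i)$ agrees for every $(k,i)\in\Gamma$, by induction on $k$. Indeed, if $s_k(i)=0$, it equals $\beta_k(i)$. If $s_k(i)\ne0$ and $s_{k-1}(i)=0$, it equals $\beta_{k-1}(i)$. Both cases are covered by \eqref{agree}. In the remaining case $(k-1,i)\in\Gamma$, and the induction hypothesis applies.

It follows that $x_l(j)$ agrees whenever $d(i,j)\le5$: either $s_l(j)=0$ and $x_l(j)=\beta_l(j)$, or $(l,j)\in\Gamma$. Finally, $y_l(j)$ depends only on the variables $x_{l'}(j')$ with $l'\ge l$ and $d_{l'}(j,j')\le1$. Thus it agrees whenever $d(i,j)\le4$.

Consequently, a node close to a node of $\Gamma$ is active for $U$ if and only if it is active for $\omega$. Hence $\Gamma$ is a component of $U$, and $U^\Gamma=\omega$. If $y^\omega(i_0)\ne0$, this is the component containing $(1,i_0)$, so $U$ determines $\omega$. The events $\mathcal E_\omega$ corresponding to the terms of the sum are therefore disjoint.
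\end{proof}

\subsection{Approximation by codes}\label{sec:approx}
\begin{lemma}\label{approx}
Let $g\in(\Z^2)^N$, $\mu_j=\lceil(|g_j|/L)^{1/2}\rceil$ and $M=\sum_j\mu_j$. There is a code $\omega$ such that
\[
 \big|\{i:|y^\omega(i)-(Pg)_i|>1\}\big|\le M/L,\qquad W(\omega)\le CM\log L+L^{-3}\Phi(Pg).
\]
\end{lemma}
\begin{proof}
Let $S=\supp g$, so that $|S|\le M$. All marks with $j\notin S$ are zero, and $\alpha_1=0$. For $j\in S$, put $n_k(j)=\lceil L^{k-1}/\mu_j\rceil\le L^{k-1}$, and choose independently
\begin{align*}
 \alpha_k(j)&=L^{k-1}&&\text{with probability }L^{1-k}&&(k\ge2),\\
 \beta_k(j)&=n_k(j)g_j&&\text{with probability }1/n_k(j)&&(k\ge1),
\end{align*}
each variable being zero otherwise. Their means are $1$ and $g_j$. If $n_k(j)>1$, then $k\ge2$ and $\mu_j<L^{k-1}$. Since $|g_j|\le L\mu_j^2$, we obtain
\begin{equation}\label{betabound}
 \beta_1(j)=g_j,\qquad|\beta_k(j)-g_j|\le L^{4(k-1)}\quad(k\ge2).
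\end{equation}

\smallskip
\noindent\emph{The sampling error.}
Put $h_k=\sum_{l\ge k}P_l(x_l-g)$. We show that
\begin{equation}\label{error}
 \E\sum_i|h_k(i)|^4\le24L^{-3}|S|\qquad(1\le k\le K).
\end{equation}
Let $b(l,j)$ be the largest $b\le l$ with $s_b(j)=0$. It depends only on $\alpha$, and $x_l(j)=\beta_{b(l,j)}(j)$. Put $f_l(j)=L^{8(b(l,j)-1)}$ if $b(l,j)\ge2$, and $f_l(j)=0$ otherwise.

Each entry of $P$ belongs to at most one $P_l$. Conditionally on $\alpha$, the vector $h_k(i)$ is therefore a sum over $j\in S$ of independent centered terms. We apply \eqref{fourth} and \eqref{betabound}, then the Cauchy--Schwarz inequality with the weights $\kappa_l(i)$, and then the symmetry of $Q_l$:
\begin{align}
 \E\Big(\sum_i|h_k(i)|^4\,\Big|\,\alpha\Big)
 &\le3\sum_i\Big(\sum_{l\ge2}\sum_{j\in S}P_l(i,j)^2f_l(j)\Big)^2\notag\\
 &\le6\sum_{l\ge2}\sum_{j,j'\in S}Q_l(j,j')f_l(j)f_l(j')\notag\\
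 &\le6\sum_{j\in S}\sum_{l\ge2}f_l(j)^2\,(Q_l\mathbf 1_S)(j).\label{overlap}
\end{align}

Fix $j\in S$ and $b\ge2$ with $s_b(j)=0$. The set $\{l:b(l,j)=b\}$ is an interval $[b,b']$, with $s_{b'+1}(j)=0$ and $s_l(j)\ne0$ for $b<l\le b'$. Thus the quantity erased at step $b$ of \eqref{rs} is $\sum_{l=b}^{b'}(Q_l\alpha_l)(j)$, and so this sum is at most $L^{-20(b-1)}$. It follows that
\begin{equation}\label{blocks}
 \sum_{l\ge2}f_l(j)^2(Q_l\alpha_l)(j)\le\sum_{b\ge2}L^{16(b-1)}L^{-20(b-1)}\le2L^{-4}.
\end{equation}
On the other hand, \eqref{Q} gives, for $l\ge2$,
\[
 \E\big|(Q_l\alpha_l-Q_l\mathbf 1_S)(j)\big|^2\le L^{l-1}\sum_{j'}Q_l(j,j')^2\le2^lL^{-39(l-1)}\le L^{-38(l-1)}.
\]
Since $f_l(j)^2\le L^{16(l-1)}$, we conclude that
\[
 \E\sum_{l\ge2}f_l(j)^2\big|(Q_l\alpha_l-Q_l\mathbf 1_S)(j)\big|\le\sum_{l\ge2}L^{-3(l-1)}\le2L^{-3}.
\]
Together with \eqref{overlap} and \eqref{blocks}, this proves \eqref{error}.

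\smallskip
\noindent\emph{The output.}
Put $t_k=\sum_{l\ge k}P_lx_l$. By \eqref{ry},
\begin{equation}\label{yt}
 |y_k(i)-t_k(i)|\le\tfrac43\,4^{-k}.
\end{equation}
As $t_1=Pg+h_1$, the inequality $|y_1(i)-(Pg)_i|>1$ implies $|h_1(i)|>2/3$. By \eqref{error}, the expected number of such $i$ is at most $CL^{-3}M$.

\smallskip
\noindent\emph{The cost.}
For $j\in S$, the mark at $(k,j)$ has modulus at most $2L^k\mu_j^2$. It is nonzero with probability at most $2\min\{1,\mu_jL^{1-k}\}\le2(\mu_jL^{1-k})^{1/2}$. The first sum in \eqref{cost} therefore has mean at most
\[
 C\sum_{j\in S}\sum_k(\mu_jL^{1-k})^{1/2}(k\log L+\log\mu_j)\le CM\log L.
\]

It remains to estimate $|Z_k|$. At most $|S|$ marks of level $k$ are nonzero. If $s_k(j)\ne0$, then $\sum_l(Q_l\alpha_l)(j)>L^{-20k}$. By \eqref{Q}, $\E\sum_j\sum_l(Q_l\alpha_l)(j)\le|S|$, and hence $\E|\supp s_k|\le L^{20k}|S|$.

If $y_k(i)\ne0$, then $|y_k(i)|>4^{-k}$ and $y_k(i)-t_k(i)=y_{k+1}(i)-t_{k+1}(i)$. Hence $|t_k(i)|>\frac23\,4^{-k}$ by \eqref{yt}. Outside the set of at most $D^k|S|$ indices within $d_k$-distance one of $S$, we have $t_k=Pg+h_k$. Therefore
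\[
 |\supp y_k|\le D^k|S|+(3\cdot4^k)^4\Big(\Phi(Pg)+\sum_i|h_k(i)|^4\Big).
\]
Using \eqref{error} once more, we obtain
\[
 \E\sum_kD^{-4k}|Z_k|\le M+L^{-4}\Phi(Pg).
\]
Choose a realization for which the cost and the number of exceptional coordinates are both at most three times their means. Since $L$ is large, it has the required properties.
\end{proof}

\subsection{A common truncation level}\label{sec:level}
Let
\[
 \psi(t)=\big(1-\big||t|-2\big|\big)_+.
\]
This function is $1$-Lipschitz, takes values in $[0,1]$ and vanishes on $[-1,1]$. It is applied to vectors coordinatewise. For a code $\omega$ with output $y^\omega(i)=(y_i',y_i'')$, define $\Delta^\omega\in\R^N$ by
\[
 \Delta^\omega_i=c_i\big(\psi(\tau y_i'')-\psi(\tau y_i')\big).
\]
The local lemma is used only in the next proof; a similar signing lemma appears in \cite[Lemma 3.1]{EW}.

\begin{lemma}\label{signs}
There are signs $\varepsilon_i$ such that, for every code $\omega$,
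\begin{equation}\label{signest}
 |\langle\varepsilon,\Delta^\omega\rangle|\le2\norm{\Delta^\omega}_2\big(W(\omega)+\tau|\supp\Delta^\omega|\big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{components} and the Cauchy--Schwarz inequality, it suffices to treat connected codes. For such a code, let $\mathcal B_\omega$ be the event that \eqref{signest} fails. Put $J_\omega=\supp\Delta^\omega$ and $\pi_\omega=\tau\mathrm e^{-W(\omega)}$. A connected code has a nonzero mark, so $2\mathrm e^{-W(\omega)}\le\tau$. By \eqref{hoeff},
\[
 \prob(\mathcal B_\omega)\le2\mathrm e^{-2W(\omega)-2\tau|J_\omega|}\le\pi_\omega\mathrm e^{-2\tau|J_\omega|}.
\]
By Lemma~\ref{kraft}, the sum of $\pi_{\omega'}$ over the connected codes with $J_{\omega'}\cap J_\omega\ne\varnothing$ is at most $\tau|J_\omega|$. Thus \eqref{lll} holds for every finite subfamily. As there are only finitely many sign vectors, one of them avoids all the events.
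\end{proof}

These signs are fixed for the rest of the section. For $f\in\R^N$ and $u\in E$, put
\[
 B(f,u)=\sum_j\rho(f_j)+\norm u_2^2+\Phi(Pf),\qquad\rho(t)=\min\big\{|t|,\sqrt{|t|/\tau}\big\}.
\]
The following approximation combines Maurey's empirical method \cite{Pisier} with the perceptron argument \cite{Novikoff}.

\begin{lemma}\label{sparse}
Let $B=B(f,u)$ and $2\le k\le m$. There is $g\in\Z^N$ such that
\begin{gather}
 \sum_j\big\lceil\sqrt{\tau|g_j|}\,\big\rceil\le C\tau4^kB,\qquad\Phi(Pg)\le CB,\label{sp1}\\
 \sum_i\big(|(Pf+u-Pg)_i|-2^{-k}\big)_+^2\le C4^{-k}B.\label{sp2}
\end{gather}
\end{lemma}
\begin{proof}
Call the first sum in \eqref{sp1} the \emph{weight} of $g$; it is subadditive. Put $\gamma=2^{-k}$ and $T=\gamma^2/\tau$, an integer dividing $1/\tau$. Round each $f_j$ independently to one of the two nearest multiples of $T$, preserving its mean, and call the result $\tilde f_j$. Its variance is at most $T\min\{|f_j|,T\}\le T\rho(f_j)$. Since $\norm{Pe_j}_2^2\le\tau$,
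\[
 \E\norm{P\tilde f-Pf}_2^2\le\gamma^2B.
\]
If $|f_j|\le1/\tau$, the weight of $\tilde f_j$ is at most one, and it is nonzero with probability at most $\rho(f_j)/T$. If $|f_j|>1/\tau$, the weight is at most $3\sqrt{\tau|f_j|}=3\tau\rho(f_j)\le3\rho(f_j)/T$. We may thus fix $\tilde f$ of weight at most $9B/T$ with $\norm{P\tilde f-Pf}_2^2\le3\gamma^2B$.

Now start with $v=u$. As long as $|v_i|>\gamma$ for some $i$, replace $v$ by $v-(\gamma/\tau)\operatorname{sgn}(v_i)Pe_i$. Since $v\in E$, we have $\langle v,Pe_i\rangle=v_i$, and so each step decreases $\norm v_2^2$ by at least $\gamma^2/\tau=T$. The procedure stops after at most $B/T$ steps. The coefficient $\gamma/\tau$ is an integer not exceeding $1/\tau$. We obtain $h\in\Z^N$, of weight at most $B/T$, with
\[
 \norm{u-Ph}_\infty\le\gamma,\qquad\norm{Ph}_2\le2\norm u_2.
\]
Take $g=\tilde f+h$. The weight estimate and \eqref{sp2} follow at once. Finally, $\norm{Pg-Pf}_2^2\le CB$, and hence $\Phi(Pg)\le CB$.
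\end{proof}

\begin{proposition}\label{level}
If $z=Pf+u+e$, with $f\in\R^N$, $u\in E$ and $\norm e_\infty\le\sqrt\tau$, then
\[
 \Big|\sum_i\varepsilon_ic_i\psi(z_i)\Big|\le Cm^{3/2}\sqrt\tau\,B(f,u).
\]
\end{proposition}
\begin{proof}
Put $B=B(f,u)$ and $\bar z=Pf+u$, so that $\Phi(\bar z)\le8B$. Let $g^{(1)}=0$, and let $g^{(k)}$ be given by Lemma~\ref{sparse} for $2\le k\le m$. Put $z^{(k)}=Pg^{(k)}$. We truncate all these vectors at the same level. By \eqref{sp1}, the sets
\[
 H_k=\{i:|\bar z_i|>\tfrac12\text{ or }|z_i^{(k)}|>\tfrac12\}
\]
satisfy $|H_k|\le CB$, uniformly in $k$. The vector $\psi(\bar z)-\psi(z^{(k)})$ is supported on $H_k$, so \eqref{sp2} gives
\begin{equation}\label{incr}
 \norm{\psi(\bar z)-\psi(z^{(k)})}_2^2\le C4^{-k}B\qquad(1\le k\le m).
\end{equation}
For $k=1$ we used only that $\psi\le1$. The vector $\psi(z)-\psi(\bar z)$ is supported on $H_1$ and bounded by $\sqrt\tau$. Combining this with \eqref{incr} for $k=m$, we get
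\begin{equation}\label{last}
 \norm{\psi(z)-\psi(z^{(m)})}_1\le C\sqrt\tau B.
\end{equation}

Fix $2\le k\le m$, and put $\Delta_i=c_i\big(\psi(z_i^{(k)})-\psi(z_i^{(k-1)})\big)$. Apply Lemma~\ref{approx} to $g=(g^{(k-1)},g^{(k)})/\tau$. Since $L=\tau^{-2}$, \eqref{sp1} gives $M\le C\tau4^kB\le CB$ and $\Phi(Pg)\le C\tau^{-4}B$. We obtain a code $\omega$ and a set $J$ with
\[
 W(\omega)\le Cm\tau4^kB,\qquad|J|\le C\tau^2B,
\]
such that $|\tau y^\omega(i)-(z_i^{(k-1)},z_i^{(k)})|\le\tau$ for $i\notin J$. Both $\Delta$ and $\Delta^\omega$ vanish outside $H_{k-1}\cup H_k\cup J$. They differ by at most $2\tau$ off $J$, and by at most $2$ on $J$. Hence, by \eqref{incr},
\[
 |\supp\Delta^\omega|\le CB,\qquad\norm{\Delta-\Delta^\omega}_1\le C\tau B,\qquad\norm{\Delta^\omega}_2^2\le C4^{-k}B.
\]
Lemma~\ref{signs} now yields
\[
 |\langle\varepsilon,\Delta\rangle|\le C\tau B+C(4^{-k}B)^{1/2}(m\tau4^kB)^{1/2}\le C\sqrt{m\tau}\,B.
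\]
Sum over $k$, note that $\psi(z^{(1)})=0$, and add \eqref{last}.
\end{proof}

\subsection{Summation over the levels}
Fix $z\in E$ and $1\le p\le2$. For $t\in\R$,
\[
 \int_0^\infty\psi(t/\lambda)\lambda^{p-1}\,d\lambda=|t|^p\int_1^3\psi(s)s^{-p-1}\,ds,
\]
and the last integral is at least $1/27$. We shall decompose each vector $z/\lambda$ as in Proposition~\ref{level}, with $B(f,u)\le B_\lambda$ for a measurable function $B_\lambda$ satisfying
\begin{equation}\label{budget}
 \int_0^\infty B_\lambda\,\lambda^{p-1}\,d\lambda\le Cm\norm z_p^p.
\end{equation}
Since $m\le\log(\mathrm e/\tau)$, integration of Proposition~\ref{level} will then give \eqref{mainest}.

\smallskip
\noindent\emph{The range $1\le p\le3/2$.}
Let $f$ retain the coordinates of $z/\lambda$ of modulus greater than one, and take $u=P(z/\lambda-f)$ and $e=0$. Since $Pf=z/\lambda-u$ and $P$ is a contraction,
\[
 B(f,u)\le C\sum_j\varphi(|z_j|/\lambda)=:B_\lambda,\qquad\varphi(s)=\min\big\{s^2,s,\sqrt{s/\tau}\big\}.
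\]
Splitting the integral at $1$ and $1/\tau$ gives $\int_0^\infty\varphi(s)s^{-p-1}\,ds\le4+\log(1/\tau)$. This proves \eqref{budget}.

\smallskip
\noindent\emph{The range $3/2\le p\le2$.}
Let $v_\lambda$ be the point of $\{v\in E:\norm v_\infty\le\lambda\}$ nearest to $z$ in the Euclidean norm. Put
\[
 F(\lambda)=\norm z_2^2-\norm{z-v_\lambda}_2^2,\qquad G(\lambda)=\lambda^{-2}\big(F(\lambda)-F(\lambda/2)\big).
\]
The function $F$ is nonnegative and nondecreasing. Since $|(z-v_\lambda)_j|\ge(|z_j|-\lambda)_+$, we have $F(\lambda)\le\sum_j\min\{z_j^2,2\lambda|z_j|\}$. For $p<2$ it follows that
\begin{equation}\label{Gint}
\begin{split}
 \int_0^\infty G(\lambda)\lambda^{p-1}\,d\lambda&=(1-2^{p-2})\int_0^\infty F(\lambda)\lambda^{p-3}\,d\lambda\\
 &\le(2-p)\Big(\frac2{p-1}+\frac1{2-p}\Big)\norm z_p^p\le3\norm z_p^p.
\end{split}
\end{equation}
By Fatou's lemma, the final bound also holds for $p=2$.

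Let $\sigma_\lambda$ be the norm of the functional $\langle z-v_\lambda,\cdot\rangle$ on $(E,\norm\cdot_\infty)$. The optimality of $v_\lambda$ means that $\langle z-v_\lambda,v_\lambda\rangle=\lambda\sigma_\lambda$. Thus, for $\lambda'\le\lambda$,
\begin{equation}\label{pyth}
\begin{split}
 F(\lambda)-F(\lambda')&=\norm{v_\lambda-v_{\lambda'}}_2^2+2\langle z-v_\lambda,v_\lambda-v_{\lambda'}\rangle\\
 &\ge\norm{v_\lambda-v_{\lambda'}}_2^2+2(\lambda-\lambda')\sigma_\lambda.
\end{split}
\end{equation}
The Hahn--Banach theorem gives $f\in\R^N$ with $Pf=(z-v_\lambda)/\lambda$ and $\norm f_1=\sigma_\lambda/\lambda$. Take
\[
 u=(v_\lambda-v_{2^{-m}\lambda})/\lambda,\qquad e=v_{2^{-m}\lambda}/\lambda.
\]
Write $G_k(\lambda)=4^{-k}G(2^{-k}\lambda)$. By \eqref{pyth},
\[
 \sum_j\rho(f_j)\le\norm f_1\le G_0(\lambda),\qquad\norm u_2^2\le\sum_{k=0}^{m-1}G_k(\lambda).
\]
Moreover, $v_\lambda/\lambda=\sum_{k\ge0}u_k$, where $u_k=(v_{2^{-k}\lambda}-v_{2^{-k-1}\lambda})/\lambda$. These vectors satisfy $\norm{u_k}_\infty\le2^{1-k}$ and $\norm{u_k}_2^2\le G_k(\lambda)$. By the triangle and H\"older inequalities,
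\[
 \Phi(v_\lambda/\lambda)\le\Big(\sum_{k\ge0}\norm{u_k}_4\Big)^4\le C\sum_{k\ge0}2^k\norm{u_k}_4^4\le C\sum_{k\ge0}2^{-k}G_k(\lambda).
\]
We may therefore take
\[
 B_\lambda=C\Big(\Phi(z/\lambda)+\sum_{k=0}^{m-1}G_k(\lambda)+\sum_{k\ge0}2^{-k}G_k(\lambda)\Big).
\]
The integral of $\Phi(z/\lambda)\lambda^{p-1}$ is $\big(\frac1p+\frac1{4-p}\big)\norm z_p^p$. By \eqref{Gint}, the integral of $G_k(\lambda)\lambda^{p-1}$ is at most $3\cdot2^{k(p-2)}\norm z_p^p\le3\norm z_p^p$. This proves \eqref{budget} and completes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorem \ref{mainlewis} and Corollary \ref{embed}}
For $\mu\in[0,\infty)^N$, write $\norm z_{q,\mu}^q=\sum_i\mu_i|z_i|^q$. In the next two lemmas all the $\mu_i$ are positive, and $E\subseteq\R^N$ is a subspace such that
\begin{equation}\label{nik}
 \norm z_\infty\le\norm z_{2,\mu}\qquad(z\in E).
\end{equation}
Let $C_0\ge1$ be the constant in Theorem~\ref{main}, and put
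\[
 \theta_k=2C_0\sum_{l\ge k}\delta(2^{-l})\le C\delta(2^{-k}).
\]
Fix an absolute constant $k_0\ge1$ with $\theta_{k_0}\le1/2$. The signs in Theorem~\ref{main} serve the exponent $2$ together with all the others, and this allows \eqref{nik} to survive repeated halving.

\begin{lemma}\label{round}
For every $k\ge k_0$ there is $\nu\in(2^{-k}\Z_{\ge0})^N$ with $\sum_i\nu_i\le\sum_i\mu_i$ and
\[
 \big|\norm z_{q,\nu}^q-\norm z_{q,\mu}^q\big|\le\theta_k\norm z_{q,\mu}^q\qquad(z\in E,\ 1\le q\le2).
\]
\end{lemma}
\begin{proof}
For all sufficiently large $k$ it is enough to round each $\mu_i$ downwards, since $2^{-k}/\min_i\mu_i\le2^{-k/2}\le\theta_k$. We continue by downward induction.

Suppose that $\nu$ has the required properties for $k+1$, where $k\ge k_0$. For $z\in E$, let $z'$ be the vector in which $z_i$ is repeated $2^{k+1}\nu_i$ times. Then
\[
 \norm{z'}_\infty^2\le\norm z_{2,\mu}^2\le2\norm z_{2,\nu}^2=2^{-k}\norm{z'}_2^2.
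\]
Let $J$ be the set of $i$ for which $2^{k+1}\nu_i$ is odd. Apply Theorem~\ref{main} to the subspace $\{z':z\in E\}$, with multiplier one on a single copy of each $i\in J$ and zero elsewhere. We obtain signs on $J$ with
\[
 2^{-k-1}\Big|\sum_{i\in J}\varepsilon_i|z_i|^q\Big|\le C_0\delta(2^{-k})\norm z_{q,\nu}^q\le(\theta_k-\theta_{k+1})\norm z_{q,\mu}^q.
\]
After reversing all the signs if necessary, $\sum_{i\in J}\varepsilon_i\le0$. Replacing $\nu_i$ by $\nu_i+2^{-k-1}\varepsilon_i$ for $i\in J$ gives the assertion for $k$.
\end{proof}

\begin{lemma}\label{weighted}
If $\max_i\mu_i\le\tau\le1$, there are signs such that
\[
 \Big|\sum_i\varepsilon_i\mu_i|z_i|^q\Big|\le C_1\delta(\tau)\norm z_{q,\mu}^q\qquad(z\in E,\ 1\le q\le2),
\]
where $C_1$ is an absolute constant.
\end{lemma}
\begin{proof}
We may assume that $\tau\le2^{-k_0}$. Let $J_k=\{i:2^{-k-1}<\mu_i\le2^{-k}\}$. If $J_k$ is nonempty, then $2^{-k}<2\tau$ and $k\ge k_0$.

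For such a $k$, take $\nu$ from Lemma~\ref{round}. Let $z'$ consist of $2^k\nu_i$ copies of each $z_i$, together with one additional copy of $z_i$ for every $i\in J_k$. Then
\[
 \norm{z'}_\infty^2\le2^{1-k}\norm{z'}_2^2,\qquad2^{-k}\norm{z'}_q^q\le4\norm z_{q,\mu}^q.
\]
Apply Theorem~\ref{main} with multipliers $2^k\mu_i$ on the additional copies and zero elsewhere. This gives signs on $J_k$ with
\[
 \Big|\sum_{i\in J_k}\varepsilon_i\mu_i|z_i|^q\Big|\le4C_0\delta(2^{1-k})\norm z_{q,\mu}^q.
\]
Summation over the $k$ with $2^{-k}<2\tau$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainlewis}]
For $x\in\R^n$ put $z_i=w_i^{-1/p}(Ax)_i$, and let $E$ be the space of these vectors. Then
\[
 \norm{z_I}_{p,w}=\norm{(Ax)_I}_p\quad(I\subseteq[N]),\qquad\norm z_{2,w}^2=\sum_jw_j^{1-2/p}\langle a_j,x\rangle^2.
\]
By \eqref{lewis} and the Cauchy--Schwarz inequality, $\langle a_i,x\rangle^2\le w_i^{2/p}\norm z_{2,w}^2$. Thus \eqref{nik} holds with $\mu=w$, and Lemma~\ref{weighted} gives \eqref{problem} with $\eta=C_1\delta(\tau)$.

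Let $r=2^h$ and $\eta_l=C_1\delta(2^l\tau)$. If $c$ is small enough, then $\sum_{l=1}^h\eta_l\le C\delta(r\tau)\le1/2$. For $0\le j\le h$ we construct a partition into $2^j$ sets $I$, each satisfying
\[
 \prod_{l=1}^j(1-\eta_l)\,\norm z_{q,w}^q\le2^j\norm{z_I}_{q,w}^q\le\prod_{l=1}^j(1+\eta_l)\,\norm z_{q,w}^q
\]
for all $z\in E$ and $1\le q\le2$. The case $j=0$ is trivial. Let $I$ be such a set, with $j<h$. The product on the left is at least $1/2$, so
\[
 \norm{z_I}_\infty^2\le\norm z_{2,w}^2\le2^{j+1}\norm{z_I}_{2,w}^2.
\]
Hence Lemma~\ref{weighted} applies to $\{z_I:z\in E\}$ with the weights $2^{j+1}w_i\le2^{j+1}\tau$. Its signs divide $I$ into two sets satisfying the estimates for $j+1$. Taking $j=h$ and $q=p$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{embed}]
Approximating a basis by simple functions, we may assume, at the cost of a distortion arbitrarily close to one, that the subspace is the range of a matrix $A$ in $\ell_p^N$. As in the preceding proof, it is isometric to a space $(E,\norm\cdot_{p,w})$ satisfying \eqref{nik}, with $\sum_iw_i=n$.

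Let $k\ge k_0$ be the least integer with $\theta_k\le\eta/4$. Then $2^k\le C\eta^{-2}\log^5(\mathrm e/\eta)$. The weights $\nu$ given by Lemma~\ref{round} have at most $2^kn$ nonzero coordinates. The map $z\mapsto(\nu_i^{1/p}z_i)_{i\in\supp\nu}$ is the required embedding.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AkS} E. Akbas and S. Sra, \emph{Boolean small-ball inequalities for discrepancy theory}, arXiv:2609.20785.
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.
\bibitem{BSS} J. Batson, D. A. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012), 1704--1721.
\bibitem{BL} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006), 495--519.
\bibitem{BLM} J. Bourgain, J. Lindenstrauss and V. Milman, \emph{Approximation of zonoids by zonotopes}, Acta Math. 162 (1989), 73--141.
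\bibitem{CP} M. B. Cohen and R. Peng, \emph{$\ell_p$ row sampling by Lewis weights}, Proc. STOC 2015, 183--192.
\bibitem{EW} \emph{Equal-weight sampling discretization of $L_p$ norms for $p>2$}, preprint, arXiv:2612.13782.
\bibitem{ES} P. Erd\H os and J. Spencer, \emph{Imbalances in $k$-colorations}, Networks 1 (1971/72), 379--385.
\bibitem{EJ} E. Ezeunala and H. Jiang, \emph{Kadison--Singer in deterministic polynomial time}, arXiv:2609.17266.
\bibitem{JS} W. B. Johnson and G. Schechtman, \emph{Finite dimensional subspaces of $L_p$}, Handbook of the geometry of Banach spaces, Vol. I, North-Holland, 2001, 837--870.
\bibitem{KS} R. V. Kadison and I. M. Singer, \emph{Extensions of pure states}, Amer. J. Math. 81 (1959), 383--400.
\bibitem{KW} D. J. Kleitman and K. J. Winston, \emph{On the number of graphs without 4-cycles}, Discrete Math. 41 (1982), 167--172.
\bibitem{Latala} R. Lata\l a, \emph{On the spectral norm of Rademacher matrices}, arXiv:2405.13656.
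\bibitem{LS} R. Lata\l a and M. Strzelecka, \emph{Operator $\ell_p\to\ell_q$ norms of Gaussian matrices}, arXiv:2502.02186.
\bibitem{Lewis} D. R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. 63 (1978), 207--212.
\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015), 327--350.
\bibitem{Novikoff} A. B. J. Novikoff, \emph{On convergence proofs for perceptrons}, Proc. Sympos. Math. Theory of Automata (New York, 1962), 615--622.
\bibitem{PT} D. M. Pellegrino and E. V. Teixeira, \emph{The Adamczak--Prochno--Strzelecka--Strzelecki conjectures}, arXiv preprint, November 2026.
\bibitem{Pisier} G. Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'analyse fonctionnelle 1980--1981, Exp. V, \'Ecole Polytechnique.
\bibitem{RR} V. Reis and T. Rothvoss, \emph{Linear-size $\ell_1$ sparsifiers}, preprint, 2026.
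\bibitem{Sch} G. Schechtman, \emph{More on embedding subspaces of $L_p$ in $\ell_r^n$}, Compositio Math. 61 (1987), 159--169.
\bibitem{T1} M. Talagrand, \emph{Embedding subspaces of $L_1$ into $\ell_1^N$}, Proc. Amer. Math. Soc. 108 (1990), 363--369.
\bibitem{T2} M. Talagrand, \emph{Embedding subspaces of $L_p$ in $\ell_p^N$}, Geometric aspects of functional analysis, Oper. Theory Adv. Appl. 77, Birkh\"auser, 1995, 311--325.
\bibitem{Weaver} N. Weaver, \emph{The Kadison--Singer problem in discrepancy theory}, Discrete Math. 278 (2004), 227--239.
\end{thebibliography}
\end{document}
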